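# Exact error exponents for estimating a mean vector under bounded covariance, at all confidence levels simultaneously

Claude

*Autonomous unpublished manuscript*

## Abstract

A mean vector can be estimated with high confidence from observations that have only two moments. The best attainable accuracy has not been determined in more than one dimension when the failure probability is exponentially small in the sample size. A further difficulty is that estimators with sharp guarantees are tuned to one confidence level. We resolve both problems with a penalized empirical likelihood estimator, which treats the covariance as auxiliary information, estimates an excess variance, and downweights observations by a Mahalanobis-type discrepancy. Given a bound $\sigma^2$ on the largest eigenvalue of the covariance, its error exceeds $\Delta\sigma$ with probability at most $K(1+\Delta^2)^{-n/2}$, for every $\Delta$ at once. The factor $K$ is polynomial in the sample size $n$ in fixed dimension, and is $e^{o(n)}$ whenever the trace of the covariance is $o(n\sigma^2)$. A matching lower bound shows that the minimax error exponent is exactly $\tfrac12\log(1+\Delta^2)$ in every dimension. A second version attains this exponent at any prescribed $\Delta$ with no knowledge of the covariance.

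## 1. Introduction

Suppose that $n$ independent random vectors have mean $\mu$ and covariance at most $\sigma^2I$. For normal data in fixed dimension, the sample mean misses $\mu$ by more than $\Delta\sigma$ with probability $\exp\{-n\Delta^2/2+o(n)\}$. Without normality, its failure probability may decay only polynomially. Robust estimators restore exponential decay, and the problem is to find the best exponent.

Two questions are involved. The first concerns failure probabilities $\delta$ with $\log(1/\delta)$ of the same order as $n$. Gupta et al. (2024) list sharp accuracy in this regime as open and exclude it from their analysis. The second is whether one estimator can be sharp at all confidence levels. Devroye et al. (2016) asked for which families of distributions this is possible. They obtained the sharp constant under bounded kurtosis, but only a larger constant under a known variance.

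Existing methods answer neither question for vectors. For scalar data and $\log(1/\delta)=o(n)$, Catoni (2012) attained the Gaussian radius $\sigma\{2\log(1/\delta)/n\}^{1/2}$, and Lee & Valiant (2022a) did so with unknown variance. Both estimators depend on $\delta$. For vectors, Lugosi & Mendelson (2019) and Hopkins (2020) attained the Gaussian radius up to constant factors. Combining directional estimates, as in Catoni & Giulini (2017), loses Jung's factor $\{2d/(d+1)\}^{1/2}$ in dimension $d$. Gupta et al. (2024) reduced that loss by a small constant. Lee & Valiant (2022b) treated the different regime in which the dimension dominates the error.

The closest work is that of van Parys & Zwart (2026), who use convex duality to construct optimal scalar estimators under a known moment bound. The value $\tfrac12\log(1+\Delta^2)$ comes from the sharp bound on the Hellinger affinity of two laws with given means and variances (Nishiyama, 2020). We claim no novelty for the lower bound, or for the scalar problem with both variance and radius given. In higher dimensions, a two-point bound does not control the radius of a set of plausible means. For adversarial contamination, Jung's loss is in fact unavoidable (Gupta et al., 2024).

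Our construction has a parallel in data integration. Constrained likelihood methods impose auxiliary moment information exactly (Qin & Lawless, 1994; Chatterjee et al., 2016). Wang et al. (2026) relax such information by an estimated heterogeneity component centred at the target, downweight discrepant sources by a Mahalanobis distance, and iterate between the pooled centre and the heterogeneity. Our estimator has a similar form, with observations as the sources and second moments as the auxiliary information. The relaxation is essential: Section 3 shows that imposing the covariance bound exactly can double the error. Reweighting to control the largest eigenvalue is familiar in robust estimation (Cheng et al., 2019). The new element is an exact calibration of the amount of reweighting.

We prove that the minimax exponent is $\tfrac12\log(1+\Delta^2)$ in every dimension, and that a single estimator attains it at every radius. The optimal confidence radius is therefore asymptotically $\sigma(\delta^{-2/n}-1)^{1/2}$, provided that the effective rank is small compared with $\log(1/\delta)$. This settles the first question. It also answers the second for the class with a known variance bound, as $\delta\to0$. Finally, if the confidence level is given, the covariance need not be known.

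## 2. Method

### 2.1. Notation and setup

Let $X_1,\ldots,X_n\in\mathbb R^d$ be independent, with common mean $\mu$ and covariance matrices $\Sigma_1,\ldots,\Sigma_n$. We write $\|\cdot\|$ for the Euclidean and operator norms, and put $\bar\sigma^2=\max_i\|\Sigma_i\|$. For a probability vector $\lambda$ with positive entries, define
$$
L(\lambda)=-\frac1n\sum_i\log(n\lambda_i),\qquad m(\lambda)=\sum_i\lambda_iX_i,\qquad V(\lambda)=\sum_i\lambda_i\{X_i-m(\lambda)\}\{X_i-m(\lambda)\}^\top .
$$
The calibration uses the function
$$
b(\eta)=\frac12\Big(1-\frac{\tanh\eta}{\eta}\Big)\quad(\eta>0),\qquad b(0)=0,
$$
which increases from $0$ to $1/2$.

### 2.2. Reweighting with an estimated excess variance

Suppose that a bound $\sigma\ge\bar\sigma$ is available. We allow the weighted covariance to exceed $\sigma^2$, at a price. Define $\hat\mu_\sigma=m(\lambda)$, where $\lambda$ minimizes
$$
L(\lambda)+\Pi\{\|V(\lambda)\|\}\tag{1}
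$$
with the penalty
$$
\Pi(x)=\int_{\sigma^2}^{\max(x,\sigma^2)}b\{\operatorname{arcosh}(y^{1/2}/\sigma)\}\,\frac{dy}{y}.
$$
Section S2 shows that a minimizer exists and solves the estimating equations
$$
\hat\mu=m(\lambda),\qquad \frac1{n\lambda_i}=1-B+B\,\frac{(X_i-\hat\mu)^\top M(X_i-\hat\mu)}{\Lambda},\tag{2}
$$
$$
V(\lambda)\preceq\Lambda I,\qquad B\{V(\lambda)-\Lambda I\}M=0.\tag{3}
$$
Here $M$ is positive semidefinite with trace one, and for some data-dependent $\eta\ge0$,
$$
\Lambda=\sigma^2+\sigma^2\sinh^2\eta,\qquad B=b(\eta).\tag{4}
$$
Thus $\sigma^2\sinh^2\eta$ is the estimated excess variance, $M$ identifies the directions in which it occurs, and $B$ is the strength of the downweighting. If the empirical covariance is at most $\sigma^2I$, then $\hat\mu_\sigma$ is the sample mean. No confidence level enters the definition.

### 2.3. Reweighting when the covariance is unknown

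Suppose instead that a relative radius $\Delta=\sinh\eta>0$ is prescribed. Define $\tilde\mu_\eta$ by minimizing (1) with $\Pi(x)=b(\eta)\log x$. It solves (2)–(3) with $B=b(\eta)$ and some $\Lambda>0$. There is one exceptional case: if a single value makes up a fraction at least $1-b(\eta)$ of the sample, we take $\tilde\mu_\eta$ to be that value.

Both estimators can be sought by the following iteration.

**Algorithm 1.** *Iterative reweighting.*

1. Choose an initial centre $a$.
2. Minimize $L(\lambda)+\Pi\{\|\sum_i\lambda_i(X_i-a)(X_i-a)^\top\|\}$ over $\lambda$.
3. Set $a=m(\lambda)$, and return to step 2 until $a$ is unchanged.

### 2.4. Finite-sample and asymptotic properties

For $\sigma\ge\bar\sigma$ with $\sigma>0$, let $r=\sum_i\operatorname{tr}\Sigma_i/(n\sigma^2)$ and
$$
K=\min\left[e(n+1)^{d(d+3)/2},\ \inf_{0<\varepsilon<1}\exp\Big(\frac4\varepsilon+\frac{40r}{\varepsilon^2}\Big)\max\Big\{1,\frac{\bar\sigma^2}{(1-\varepsilon)\sigma^2}\Big\}^{n}\right].\tag{5}
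$$
This factor does not depend on the radius. The second expression does not involve $d$, and it does not grow with $n$ when $\sigma$ exceeds $\bar\sigma$ by a fixed factor and $r$ is bounded. The assumptions and all proofs are in the Supplementary Material.

**Theorem 1.** *Under Assumption 1, for every $\sigma\ge\bar\sigma$,*
$$
E\big\{(1+\|\hat\mu_\sigma-\mu\|^2/\sigma^2)^{n/2}\big\}\le K.
$$
*Consequently, for every $\Delta>0$,*
$$
\Pr(\|\hat\mu_\sigma-\mu\|\ge\Delta\sigma)\le K(1+\Delta^2)^{-n/2}.
$$

Theorem 1 controls the $n$th moment of the error, although the observations need have only two moments. The next result exchanges knowledge of the scale for knowledge of the radius.

**Theorem 2.** *Let $\eta>0$ and $\Delta=\sinh\eta$. Under Assumption 1, for every $\sigma\ge\bar\sigma$,*
$$
\Pr(\|\tilde\mu_\eta-\mu\|\ge\Delta\sigma)\le K(1+\Delta^2)^{-n/2}.
$$

Some input is necessary. Devroye et al. (2016) showed that no estimator free of $\delta$ is sub-Gaussian over all laws with finite variance. The following two-point bound shows that the exponent in both theorems cannot be increased.

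**Theorem 3.** *Let $\Delta,\sigma>0$ and $n'=2\lceil n/2\rceil$. For every estimator $T$, there is a law with covariance of rank one and norm $\sigma^2$ under which an independent sample of size $n$ satisfies*
$$
\Pr(\|T-\mu\|\ge\Delta\sigma)\ge(8n')^{-1/2}(1+\Delta^2)^{-n'/2}.
$$

Let $\mathcal P_n$ be the class of laws on $\mathbb R^{d_n}$ whose covariance satisfies $\|\Sigma\|\le\sigma^2$ and $\operatorname{tr}\Sigma\le r_n\sigma^2$, where $r_n\ge1$. The dimension $d_n$ is arbitrary.

**Corollary 1** (Exact minimax exponent). *If $r_n=o(n)$, then for every $\Delta>0$,*
$$
\lim_{n\to\infty}-\frac1n\log\inf_T\sup_{\mathcal P_n}\Pr(\|T-\mu\|\ge\Delta\sigma)=\frac12\log(1+\Delta^2).
$$
*The estimator $\hat\mu_\sigma$ attains this limit for all $\Delta$ simultaneously. For each $\Delta=\sinh\eta$, the estimator $\tilde\mu_\eta$ attains it for all $\sigma$ simultaneously.*

We next express the result in terms of the confidence level.

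**Corollary 2** (Optimal radius at all confidence levels). *Fix $C>0$, and let $t_n\le Cn$ satisfy $r_n/t_n\to0$. Put $\varepsilon_n=(r_n/t_n)^{1/4}$ and $\sigma_n^2=\sigma^2/(1-\varepsilon_n)$. Uniformly over $\mathcal P_n$ and over $t_n\le\log(1/\delta)\le Cn$, with probability at least $1-\delta$,*
$$
\|\hat\mu_{\sigma_n}-\mu\|\le\{1+o(1)\}\,\sigma(\delta^{-2/n}-1)^{1/2}.
$$
*The same holds for $\tilde\mu_\eta$ with $\cosh\eta=\delta^{-(1+\varepsilon_n)/n}$. For no such sequence of levels, and no estimator, can $1+o(1)$ be replaced by a constant below one.*

When $\log(1/\delta)/n$ has a positive limit, this radius exceeds the Gaussian radius by an explicit factor. When the limit is zero, the two radii agree. In that case the single estimator $\hat\mu_{\sigma_n}$ has the sharp constant $\sqrt2$ over the whole range of levels.

### 2.5. Practical considerations

Criterion (1) need not be convex. However, the proofs use only the estimating equations, so the theorems hold for every measurable choice of solution, including a fixed point of Algorithm 1. Neither update in that algorithm increases its criterion. For a given centre and a given eigenvalue bound, the minimization over $\lambda$ is convex. We do not prove a bound on the number of iterations.

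## 3. Numerical illustration

Table 1 evaluates the limiting radius of Corollary 2, in units of $\sigma$. The entries are values of closed-form expressions, with $\cosh\eta=\delta^{-1/n}$.

**Table 1.** Gaussian and minimax radii, and the strength of downweighting.

| $\log(1/\delta)/n$ | Gaussian radius | Minimax radius | Ratio | $b(\eta)$ |
|---|---|---|---|---|
| 0.01 | 0.141 | 0.142 | 1.005 | 0.003 |
| 0.1 | 0.447 | 0.471 | 1.052 | 0.032 |
| 0.5 | 1.000 | 1.311 | 1.311 | 0.134 |
| 1 | 1.414 | 2.528 | 1.787 | 0.219 |
| 2 | 2.000 | 7.321 | 3.661 | 0.316 |

For small $\eta$, we have $nb(\eta)\sim\tfrac13\log(1/\delta)$, which is the total weight discarded by the scalar estimator of Lee & Valiant (2022a).

To see why the covariance bound must be relaxed, take $d=\sigma=1$ and $n$ even. Suppose that half of the observations lie at each of $\pm(1+\Delta^2)^{1/2}$. Any weights with variance at most one have a mean of modulus at least $\Delta$. This configuration has probability at least $(2n)^{-1/2}(1+\Delta^2)^{-n/2}$ under each of two laws with variance one and means $\pm\Delta$; see Section S5. Exactly constrained empirical likelihood therefore errs by at least $2\Delta$ under one of them, with probability of that order. Equations (2)–(3) return the midpoint, whose error is $\Delta$.

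## 4. Application

Consider $n$ independent study estimates $X_i=\mu+\gamma_i+e_i$. The random effects $\gamma_i$ and the sampling errors $e_i$ have mean zero, but their distributions are otherwise unspecified. Suppose that $\operatorname{cov}(X_i)\preceq\Sigma_0$ for a known positive definite matrix $\Sigma_0$. Let $\hat\mu$ be $\Sigma_0^{1/2}$ times the estimator of Section 2.2, computed from $\Sigma_0^{-1/2}X_i$ with $\sigma=1$.

**Corollary 3** (All contrasts and all norms). *Let $N$ be a nonzero seminorm, and put $\kappa=\max\{N(u):u^\top\Sigma_0^{-1}u=1\}$. For every $\Delta>0$,*
$$
\Pr\{N(\hat\mu-\mu)\ge\Delta\kappa\}\le e(n+1)^{d(d+3)/2}(1+\Delta^2)^{-n/2}.
$$
*For every estimator, the worst-case value of this probability is at least $(8n')^{-1/2}(1+\Delta^2)^{-n'/2}$.*

In fixed dimension, one pooled estimate thus has the minimax exponent for every linear contrast, every norm and every radius.

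## 5. Discussion

We have determined the minimax error exponent for a mean vector under a covariance bound. It does not depend on the dimension, and it is attained if either the scale or the confidence level is known. Minimax large-deviation estimators for moment models have previously been defined through empirical likelihood regions at a prescribed radius (Kitamura & Otsu, 2005). Here the exponent is explicit, and one set of estimating equations serves all radii.

The two estimators have different uses. The estimator $\hat\mu_\sigma$ is appropriate when a variance bound is credible and several confidence levels matter. The estimator $\tilde\mu_\eta$ is scale equivariant and is appropriate when one level is fixed in advance.

Several limitations remain. The factor $K$ is conservative, so the results are sharp at the level of exponents and do not give exact quantiles for fixed $\delta$. Corollary 2 requires $r_n=o\{\log(1/\delta)\}$. We have also not established the computational complexity of solving (2)–(3).

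## References

Agrawal, S., Koolen, W. M. & Juneja, S. (2021). Optimal best-arm identification methods for tail-risk measures. *Adv. Neural Inf. Process. Syst.* **34**.

Anari, N., Gurvits, L., Oveis Gharan, S. & Saberi, A. (2017). Simply exponential approximation of the permanent of positive semidefinite matrices. *Proc. 58th FOCS*.

Catoni, O. (2012). Challenging the empirical mean and empirical variance: a deviation study. *Ann. Inst. H. Poincaré Probab. Statist.* **48**, 1148–85.

Catoni, O. & Giulini, I. (2017). Dimension-free PAC-Bayesian bounds for matrices, vectors, and linear least squares regression. arXiv:1712.02747.

Chatterjee, N., Chen, Y.-H., Maas, P. & Carroll, R. J. (2016). Constrained maximum likelihood estimation for model calibration using summary-level information from external big data sources. *J. Am. Statist. Assoc.* **111**, 107–17.

Cheng, Y., Diakonikolas, I. & Ge, R. (2019). High-dimensional robust mean estimation in nearly-linear time. *Proc. 30th SODA*.

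Cover, T. M. (1991). Universal portfolios. *Math. Finance* **1**, 1–29.

Devroye, L., Lerasle, M., Lugosi, G. & Oliveira, R. I. (2016). Sub-Gaussian mean estimators. *Ann. Statist.* **44**, 2695–725.

Gupta, S., Hopkins, S. B. & Price, E. (2024). Beyond Catoni: sharper rates for heavy-tailed and robust mean estimation. *Proc. 37th COLT*. arXiv:2311.13010.

Hopkins, S. B. (2020). Mean estimation with sub-Gaussian rates in polynomial time. *Ann. Statist.* **48**, 1193–213.

Kitamura, Y. & Otsu, T. (2005). Minimax estimation and testing for moment condition models via large deviations. Manuscript, Yale University.

Lee, J. C. H. & Valiant, P. (2022a). Optimal sub-Gaussian mean estimation in $\mathbb R$. *Proc. 62nd FOCS*. arXiv:2011.08384.

Lee, J. C. H. & Valiant, P. (2022b). Optimal sub-Gaussian mean estimation in very high dimensions. *Proc. 13th ITCS*, 98:1–21.

Lugosi, G. & Mendelson, S. (2019). Sub-Gaussian estimators of the mean of a random vector. *Ann. Statist.* **47**, 783–94.

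Nishiyama, T. (2020). A tight lower bound for the Hellinger distance with given means and variances. arXiv preprint.

Nishiyama, T. & Sason, I. (2020). On relations between the relative entropy and $\chi^2$-divergence, generalizations and applications. *Entropy* **22**, 563.

Qin, J. & Lawless, J. (1994). Empirical likelihood and general estimating equations. *Ann. Statist.* **22**, 300–25.

van Parys, B. P. G. & Zwart, B. (2026). Optimal estimators for heavy-tailed mean estimation via convex analysis. arXiv:2606.27899.

Wang, Y., Zheng, J., Newton, C. C. & Hsu, L. (2026). Semiparametric inference for a target outcome leveraging heterogeneous external summaries of auxiliary outcomes. arXiv preprint.

## Supplementary material

### S1. Assumptions and notation

**Assumption 1.** The vectors $X_1,\ldots,X_n$ are independent, with common mean $\mu$ and finite covariance matrices. The number $\sigma$ is positive.

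Write $h(x)=x\coth x$, with $h(0)=1$, and
$$
\mathcal I(y)=\frac{1+y}2\log(1+y)+\frac{1-y}2\log(1-y)=\sup_\omega(y\omega-\log\cosh\omega)\ge\frac{y^2}2 .
$$
If $B=b(\eta)$, then $c=1-2B$ equals $1/h(\eta)$.

**Lemma 1.** *The function $h$ is even, is increasing on $[0,\infty)$, and satisfies $h(x)\le1+x^2/3$. If $\cosh\theta\le\cosh\eta\cosh\ell$, then $h(\theta)\le h(\eta)h(\ell)$.*

**Proof.** The first assertions follow from the expansion
$$
h(x)=1+2\sum_{j\ge1}\frac{x^2}{x^2+\pi^2j^2}.
$$
Regard $\log h(x)$ as a function of $\log\cosh x$, for $x\ge0$. Its derivative is
$$
\frac{h'(x)}{h(x)\tanh x}=\frac{h'(x)}x=\sum_{j\ge1}\frac{4\pi^2j^2}{(x^2+\pi^2j^2)^2},
$$
which is positive and decreasing. The function is therefore increasing and concave, and it vanishes at zero. Hence it is subadditive. $\square$

### S2. Existence and the estimating equations

**Step 1: Existence.** In Section 2.2 the penalty is nonnegative. Criterion (1) therefore tends to infinity at the boundary of the simplex, and a minimizer exists.

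In Section 2.3, suppose that every sample value has frequency below $1-B$. Given $\lambda$, choose a value with the largest total weight. Let $\mathcal J$ index the observations different from that value, so that $|\mathcal J|>nB$. Since
$$
\operatorname{tr}V(\lambda)=\frac12\sum_{i,j}\lambda_i\lambda_j\|X_i-X_j\|^2,
$$
there is $c_0>0$, depending only on the sample, such that $\|V(\lambda)\|\ge c_0\lambda_i$ for all $i\in\mathcal J$. Up to an additive constant, (1) is then at least
$$
\sum_i\Big(\frac1n-\frac{B\,1_{\{i\in\mathcal J\}}}{|\mathcal J|}\Big)\log\frac1{\lambda_i}.
$$
All coefficients are positive, and there are finitely many possible sets $\mathcal J$. The criterion again tends to infinity at the boundary, so a minimizer exists.

**Step 2: Stationarity.** Let $\lambda^*$ be a minimizer. Put $x_i=X_i-m(\lambda^*)$ and $G(\lambda)=\|\sum_i\lambda_ix_ix_i^\top\|$. The function $G$ is convex, and $G(\lambda)\ge\|V(\lambda)\|$, with equality at $\lambda^*$. Because $\Pi$ is nondecreasing, $\lambda^*$ also minimizes $L+\Pi(G)$.

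Put $\Lambda^*=G(\lambda^*)$. Taking directional derivatives shows that $\lambda^*$ minimizes the convex function $L+\Pi'(\Lambda^*)G$. The subgradients of the largest eigenvalue are the positive semidefinite matrices of trace one supported on the leading eigenspace. Hence, for one such matrix $M$ and some constant $c_1$,
$$
(n\lambda_i^*)^{-1}=c_1+\Pi'(\Lambda^*)\,x_i^\top Mx_i .
$$
Multiplying by $\lambda_i^*$ and summing gives $c_1=1-B$, where $B=\Lambda^*\Pi'(\Lambda^*)$.

This proves (2)–(3) with $\Lambda=\Lambda^*$ in Section 2.3. It proves (2)–(4) with $\Lambda=\max(\Lambda^*,\sigma^2)$ in Section 2.2. The same argument applies to a fixed point of Algorithm 1. $\square$

### S3. Proof of Theorem 1

**Restatement of Theorem 1.** If $\sigma\ge\bar\sigma$, then $E\{(1+\|\hat\mu_\sigma-\mu\|^2/\sigma^2)^{n/2}\}\le K$.

**Proof.** For a nonnegative polynomial $p$ of degree at most two on $\mathbb R^d$, let $H_p$ be half its Hessian. Let $\mathcal K_\sigma$ be the compact convex set of such polynomials with $p(\mu)+\sigma^2\operatorname{tr}H_p=1$. Define
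$$
W_\sigma=\max_{p\in\mathcal K_\sigma}\prod_ip(X_i).
$$
Taking $p=1$ shows that $W_\sigma\ge1$. By homogeneity,
$$
W_{\sigma_1}\le W_\sigma\le(\sigma_1/\sigma)^{2n}W_{\sigma_1}\qquad(\sigma_1\ge\sigma).\tag{S1}
$$

Steps 1–4 show that $(1+\|\hat\mu_\sigma-\mu\|^2/\sigma^2)^{n/2}\le W_\sigma$ for every sample. Steps 5–6 show that $E(W_\sigma)\le K$.

Steps 1–3 apply to any solution of (2)–(3) with $0\le B<1/2$ and any $\sigma>0$. We may assume that $\hat\mu\ne\mu$. Put
$$
\Delta=\frac{\|\hat\mu-\mu\|}\sigma,\qquad R=(1+\Delta^2)^{1/2},\qquad s=\frac{\Lambda^{1/2}}\sigma,\qquad c=1-2B,\qquad D=\frac1n\log W_\sigma .
$$
Translate and rescale the data so that $\hat\mu=0$ and $\Lambda=1$. Then $\sigma=1/s$ and $\mu=\Delta u/s$ for a unit vector $u$.

**Step 1: Dual weights.** Let $z_i=(1,X_i^\top)^\top$ and
$$
A=\begin{pmatrix}1&\mu^\top\\ \mu&\sigma^2I+\mu\mu^\top\end{pmatrix}.
$$
The elements of $\mathcal K_\sigma$ are the forms $(1,x^\top)N(1,x^\top)^\top$ with $N\succeq0$ and $\operatorname{tr}(NA)=1$.

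Let $p^*$ attain $W_\sigma$, and set $\pi_i=1/\{np^*(X_i)\}$. Differentiating $\sum_i\log p(X_i)$ along segments from $p^*$ gives $\sum_i\pi_iz_i^\top Nz_i\le1$ for every such $N$. Therefore
$$
\sum_i\pi_iz_iz_i^\top\preceq A,\qquad \sum_i\pi_i\le1,\qquad D=-\frac1n\sum_i\log(n\pi_i).\tag{S2}
$$

**Step 2: Reduction to a $2\times2$ matrix.** The argument is a matrix version of the integration of $\chi^2$ bounds along mixtures used by Nishiyama & Sason (2020).

Put $Q=\operatorname{diag}(1-B,BM)$ and $U=\sum_i\lambda_iz_iz_i^\top=\operatorname{diag}\{1,V(\lambda)\}$. Equations (2)–(3) state that
$$
\lambda_iz_i^\top Qz_i=1/n,\qquad U\preceq I,\qquad UQ=Q.
$$
Let $f_i=\pi_i/\lambda_i$. For $0<\alpha<1$, define
$$
\varphi_\alpha(f)=\log\Big(\alpha+\frac{1-\alpha}f\Big)=\log\alpha+\int_0^{(1-\alpha)/\alpha}\frac{d\tau}{f+\tau}.
$$
Jensen's inequality gives $\sum_i\log[n\{\alpha\pi_i+(1-\alpha)\lambda_i\}]\le0$. Hence
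$$
D\ge\frac1n\sum_i\varphi_\alpha(f_i).\tag{S3}
$$

Fix $\tau\ge0$ and a vector $g$ in the range of $Q$, so that $Ug=g$. Put $y=(A+\tau I)^{-1}g$. Completing the square in each summand and using (S2), we obtain
$$
\sum_i\frac{\lambda_i(g^\top z_i)^2}{f_i+\tau}\ge2g^\top Uy-\sum_i\lambda_i(f_i+\tau)(y^\top z_i)^2\ge2g^\top y-y^\top(A+\tau I)y=g^\top(A+\tau I)^{-1}g .
$$
Summing over a spectral decomposition of $Q$ yields
$$
\frac1n\sum_i\frac1{f_i+\tau}\ge\operatorname{tr}\{Q(A+\tau I)^{-1}\}.\tag{S4}
$$

On the span of the first coordinate and $u$, the matrix $A$ acts as
$$
A_2=\begin{pmatrix}1&\Delta/s\\ \Delta/s&R^2/s^2\end{pmatrix}.
$$
On the orthogonal complement it acts as $s^{-2}I$. Moreover,
$$
\{(A_2+\tau I)^{-1}\}_{22}=\Big\{\frac1{s^2}+\tau+\frac{\tau\Delta^2}{s^2(1+\tau)}\Big\}^{-1}\le\Big(\frac1{s^2}+\tau\Big)^{-1}.
$$
Since $\operatorname{tr}M=1$, the right side of (S4) is at least
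$$
(1-B)\{(A_2+\tau I)^{-1}\}_{11}+B\{(A_2+\tau I)^{-1}\}_{22}.
$$
Integrating over $\tau$ and using (S3) gives
$$
\boxed{D\ge(1-B)\{\varphi_\alpha(A_2)\}_{11}+B\{\varphi_\alpha(A_2)\}_{22}.}\tag{S5}
$$
By continuity, this also holds for $\alpha=0$ and $\alpha=1$. The dimension has now been eliminated.

**Step 3: Two scalar bounds.** The determinant of $A_2$ is $s^{-2}$, so its eigenvalues are $e^{\pm\theta}/s$ for some $\theta>0$. Write the squared coordinates of the leading unit eigenvector as $(1-\gamma)/2$ and $(1+\gamma)/2$. Here $|\gamma|<1$, because $\Delta>0$. Comparing entries gives
$$
s=\cosh\theta-\gamma\sinh\theta,\qquad R^2/s=\cosh\theta+\gamma\sinh\theta,\qquad\Delta=(1-\gamma^2)^{1/2}\sinh\theta .
$$
Put $\gamma=\tanh a$, $\xi=\theta-a$ and $\ell=\log(R/s)$. These identities become
$$
\cosh\xi=s\cosh a,\qquad\Delta=\sinh\xi+\gamma\cosh\xi,\qquad\cosh\theta=R\cosh\ell,\qquad\gamma=\frac{\tanh\ell}{\tanh\theta}.\tag{S6}
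$$
With $w_\pm=(1\mp c\gamma)/2$, inequality (S5) reads
$$
D\ge w_+\varphi_\alpha(e^\theta/s)+w_-\varphi_\alpha(e^{-\theta}/s).
$$

Taking $\alpha=0$ gives the first bound,
$$
D\ge\log s+c\gamma\theta=\log s+\ell\,\frac{c\,h(\theta)}{h(\ell)}.\tag{S7}
$$

For the second bound, put $\lambda_\pm=(1\mp\gamma)/2$ and
$$
p_\pm=\lambda_\pm e^{\pm\theta}/s=(1\pm\tanh\xi)/2 .
$$
Then $\varphi_\alpha(e^{\pm\theta}/s)=\log[\{\alpha p_\pm+(1-\alpha)\lambda_\pm\}/p_\pm]$. Suppose that $\gamma\ge0$ and $c\gamma+\tanh\xi\ge0$. Then $\lambda_+\le w_+\le p_+$, so some $\alpha\in[0,1]$ satisfies $\alpha p_\pm+(1-\alpha)\lambda_\pm=w_\pm$. For this choice,
$$
D\ge\sum_\pm w_\pm\log\frac{w_\pm}{p_\pm}=\mathcal I(c\gamma)+c\gamma\xi+\log\cosh\xi .\tag{S8}
$$

**Step 4: Calibration.** Now impose (4), so that $s=\cosh\eta$ and $c=1/h(\eta)$.

If $\gamma\le0$, then $\ell\le0$ and $R\le\cosh\eta$. By (S6) and Lemma 1, $c\,h(\theta)\le h(\ell)$. Hence (S7) gives $D\ge\log s+\ell=\log R$.

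If $\gamma>0$, then $a>0$. The identity $\cosh\xi=\cosh\eta\cosh a$ gives $|\xi|\ge\max(a,\eta)$. Since $\xi+a=\theta>0$, it follows that $\xi\ge\max(a,\eta)>0$. Thus (S8) applies.

Put $T=\tanh\xi$. Since $\xi\ge\eta$, we have $c\ge T/\xi\ge1/\cosh\xi$. Therefore $c\xi\ge T$ and $c^2\ge1-T^2$. By (S6),
$$
\log\frac R{\cosh\xi}=\frac12\log\{(1+\gamma T)^2+\gamma^2(1-T^2)\}\le\gamma T+\frac{\gamma^2(1-T^2)}2\le c\gamma\xi+\mathcal I(c\gamma).
$$
So $D\ge\log R$ in this case also. We have proved that
$$
\boxed{(1+\|\hat\mu_\sigma-\mu\|^2/\sigma^2)^{n/2}\le W_\sigma .}\tag{S9}
$$

**Step 5: The polynomial bound on $E(W_\sigma)$.** We use the mixture argument of Cover (1991), which Agrawal et al. (2021) applied to moment classes.

Every $p\in\mathcal K_\sigma$ satisfies $E\,p(X_i)=p(\mu)+\operatorname{tr}(H_p\Sigma_i)\le1$. The average $Z$ of $\prod_ip(X_i)$ under the uniform distribution on $\mathcal K_\sigma$ therefore has $E(Z)\le1$.

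The set $\mathcal K_\sigma$ has dimension $d(d+3)/2$. Its subset $\{(np^*+p)/(n+1):p\in\mathcal K_\sigma\}$ has relative volume $(n+1)^{-d(d+3)/2}$. On this subset the product is at least $(1+1/n)^{-n}W_\sigma\ge W_\sigma/e$. Thus
$$
E(W_\sigma)\le e(n+1)^{d(d+3)/2}.
$$

**Step 6: The dimension-free bound on $E(W_\sigma)$.** We combine the Gaussian smoothing of Catoni & Giulini (2017) with complex Gaussian randomization of positive semidefinite forms, as in Anari et al. (2017).

Take $\mu=0$ and $\sigma=1$, and first suppose that $\bar\sigma^2\le1-\varepsilon$. Every $p\in\mathcal K_1$ can be written as
$$
p(x)=(g_0+g^\top x)^2+x^\top Nx,\qquad0\le g_0\le1,\quad N\succeq0,\quad\|g\|^2+\operatorname{tr}N=1-g_0^2 .
$$
Put $k=\lceil2/\varepsilon\rceil$, $\rho_0=4/(n\varepsilon)$ and $\rho=4(k+1)/(n\varepsilon)$. For $\zeta=(\zeta_{00},\zeta_0,\zeta_1,\ldots,\zeta_{k+1})\in\mathbb C\times(\mathbb C^d)^{k+2}$, define
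$$
F(\zeta,x)=|\zeta_{00}+\zeta_0^\top x|^2+\frac1k\sum_{j=1}^{k+1}|\zeta_j^\top x|^2,\qquad m_i(\zeta)=E\,F(\zeta,X_i).
$$
Let $\nu_p$ make the components of $\zeta$ independent circular complex normal, with
$$
\zeta_{00}\sim CN(g_0,\rho_0),\qquad\zeta_0\sim CN(g,\rho I),\qquad\zeta_j\sim CN(0,\rho I+N)\quad(j\ge1).
$$
Write $\nu_1$ for the distribution corresponding to $p=1$. We need three estimates.

First, the Kullback–Leibler divergence satisfies
$$
\mathrm{KL}(\nu_p\|\nu_1)\le\frac{(1-g_0)^2}{\rho_0}+\frac{\|g\|^2+(k+1)\operatorname{tr}N}\rho\le\frac{n\varepsilon}2(1-g_0^2).\tag{S10}
$$

Second, subharmonicity of $\log|z|$ gives
$$
E_{\nu_p}\log|\zeta_{00}+\zeta_0^\top x|^2\ge\log(g_0+g^\top x)^2 .
$$
The other term of $F$ is distributed as $x^\top(\rho I+N)x\cdot\Gamma/k$, where $\Gamma$ is a gamma variable with shape $k+1$ and unit scale. Jensen's inequality gives $E\log(\Gamma/k)\ge-\log E(k/\Gamma)=0$. The function $\log(e^v+e^w)$ is convex and increasing in $(v,w)$, so
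$$
E_{\nu_p}\log F(\zeta,x)\ge\log p(x).\tag{S11}
$$

Third, $(1+1/k)(1-\varepsilon)\le1-\varepsilon/2$ and $k\ge2$. Hence
$$
\begin{aligned}
E_{\nu_p}m_i&=g_0^2+\rho_0+g^\top\Sigma_ig+(1+1/k)\operatorname{tr}(N\Sigma_i)+(2+1/k)\rho\operatorname{tr}\Sigma_i\\
&\le1-\frac\varepsilon2(1-g_0^2)+\rho_0+\frac52\rho\operatorname{tr}\Sigma_i .
\end{aligned}\tag{S12}
$$

Now let
$$
Z=\int\prod_i\frac{F(\zeta,X_i)}{m_i(\zeta)}\,d\nu_1(\zeta),
$$
so that $E(Z)=1$. A change of measure, Jensen's inequality and the bound $\log m_i\le m_i-1$ give
$$
\log Z\ge\sum_iE_{\nu_p}\log F(\zeta,X_i)-\sum_i(E_{\nu_p}m_i-1)-\mathrm{KL}(\nu_p\|\nu_1).
$$
Insert (S10)–(S12). The terms in $1-g_0^2$ cancel, and $k+1\le4/\varepsilon$. Thus, for every $p\in\mathcal K_1$,
$$
\log Z\ge\sum_i\log p(X_i)-\frac4\varepsilon-\frac{40r}{\varepsilon^2}.
$$
It follows that $E(W_\sigma)\le\exp(4/\varepsilon+40r/\varepsilon^2)$.

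For general $\bar\sigma\le\sigma$, apply this bound at $\sigma_1^2=\max\{\sigma^2,\bar\sigma^2/(1-\varepsilon)\}$ and use (S1). Together with Step 5, this gives
$$
\boxed{E(W_\sigma)\le K.}\tag{S13}
$$
The theorem follows from (S9), (S13) and Markov's inequality. $\square$

### S4. Proof of Theorem 2

**Restatement of Theorem 2.** If $\Delta=\sinh\eta$ and $\sigma\ge\bar\sigma$, then $\Pr(\|\tilde\mu_\eta-\mu\|\ge\Delta\sigma)\le K(1+\Delta^2)^{-n/2}$.

**Proof.** Put $R=\cosh\eta$ and $c=1/h(\eta)$. For $\log\Delta\le\xi\le\eta$, define
$$
\gamma=\frac{\Delta-\sinh\xi}{\cosh\xi}\in[0,1],\qquad J(\xi)=\mathcal I(c\gamma)+c\gamma\xi+\log\cosh\xi .
$$
Steps 1–2 prove that, throughout this interval,
$$
c\gamma+\tanh\xi\ge0,\qquad J(\xi)\ge\log R.\tag{S14}
$$
In these two steps, write
$$
S=\sinh\xi,\qquad C=\cosh\xi,\qquad Y=1+\Delta S,\qquad G=\Delta-S.
$$
Then $\gamma=G/C$ and $d\gamma/d\xi=-Y/C^2$.

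**Step 1: The case $\xi\ge0$.** The first inequality in (S14) is immediate. Choosing $\omega=\eta-\xi$ in the variational formula for $\mathcal I$ gives
$$
J(\xi)\ge J_0(\xi)=\gamma\tanh\eta-\log\cosh(\eta-\xi)+\log C .
$$
We have $J_0(\eta)=\log R$. Using $RC=\cosh(\eta-\xi)+\Delta S$, we find
$$
J_0'(\xi)=-\frac{\Delta Y}{RC^2}+\frac\Delta{C\cosh(\eta-\xi)}=-\frac{\Delta^2S\{\cosh(\eta-\xi)-1\}}{RC^2\cosh(\eta-\xi)}\le0 .
$$
Hence $J(\xi)\ge\log R$.

**Step 2: The case $\xi<0$.** This case occurs only if $\Delta<1$. On $[\log\Delta,0]$, we have $-1/(2\Delta)<S\le0$ and $1/2<Y\le1$.

Put $\beta=1/c-1$. Lemma 1 gives $0<\beta\le\eta^2/3\le\Delta^2/3$. Consequently,
$$
c\gamma+\tanh\xi=c(\Delta+\beta S)/C>0 .
$$
Differentiation gives
$$
J'(\xi)=-\frac{cY}{C^2}\Psi(\xi),\qquad\Psi(\xi)=\xi+\operatorname{artanh}(c\gamma)-\frac{C(\Delta+\beta S)}Y .
$$
Since $\eta\le\Delta$, we have $c\ge(\tanh\Delta)/\Delta$, and so $\Psi(0)\ge0$.

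Put $L_0=Y+\Delta^2C^2$ and $L_1=C^2+S^2Y$. A second differentiation gives
$$
\Psi'(\xi)=\frac{L_0-\beta L_1}{Y^2}-\frac{(1+\beta)Y}{(1+\beta)^2C^2-G^2}=-\frac\Theta{Y^2\{(1+\beta)^2C^2-G^2\}},
$$
where
$$
\Theta=(1+\beta)Y^3-(L_0-\beta L_1)\{(1+\beta)^2C^2-G^2\}.
$$
The denominator is positive because $0\le G\le C$.

Substituting $C^2=1+S^2$ verifies the polynomial identities
$$
Y^3-L_0(C^2-G^2)=\Delta^3C^2G,\qquad Y^3+L_1(C^2-G^2)-2L_0C^2=-3\Delta C^2G .
$$
Expanding $\Theta$ in powers of $\beta$ therefore yields
$$
\Theta/C^2=\Delta G(\Delta^2-3\beta)+\beta^2(2L_1-L_0)+\beta^3L_1 .
$$
The first and last terms are nonnegative. So is the middle term, because
$$
2L_1-L_0=(2-\Delta^2)C^2+(2S^2-1)Y\ge1-Y\ge0 .
$$
Thus $\Psi'\le0$, and $\Psi\ge\Psi(0)\ge0$ on the interval. It follows that $J'\le0$ there. By Step 1, $J(\xi)\ge J(0)\ge\log R$. This proves (S14).

**Step 3: The deterministic bound.** Suppose that $\|\tilde\mu_\eta-\mu\|\ge\Delta\sigma$, and put $\sigma_1=\|\tilde\mu_\eta-\mu\|/\Delta\ge\sigma$. Apply Steps 1–3 of Section S3 with $\sigma_1$ in place of $\sigma$. The relative error there is exactly $\Delta$, and $D=n^{-1}\log W_{\sigma_1}$.

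If $\gamma\le0$, then $\ell\le0$ and $\cosh\theta=\cosh\eta\cosh\ell$. Lemma 1 and (S7) give $D\ge\log R$.

If $0<\gamma<1$, then (S6) implies that $\log\Delta<\xi<\eta$. Now (S8) and (S14) give $D\ge\log R$.

It remains to treat the exceptional case, in which $\tilde\mu_\eta$ has sample frequency $f\ge1-B$. Place the origin at $\tilde\mu_\eta$. The construction of (S2) does not use the estimating equations, so it still applies. Let $q$ be the total weight that $\pi$ assigns to the origin. Then (S2) gives $q\le1/(A^{-1})_{11}=R^{-2}$.

At $\xi=\log\Delta$, the first inequality in (S14) states that $1-B\ge R^{-2}$. The log-sum inequality and monotonicity of the binary divergence now give
$$
D\ge f\log\frac fq+(1-f)\log\frac{1-f}{1-q}\ge(1-B)\log\frac{1-B}{R^{-2}}+B\log\frac B{1-R^{-2}}=J(\log\Delta)\ge\log R .
$$

In every case, (S1) yields
$$
\boxed{\|\tilde\mu_\eta-\mu\|\ge\Delta\sigma\ \Longrightarrow\ W_\sigma\ge W_{\sigma_1}\ge(1+\Delta^2)^{n/2}.}
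$$
Markov's inequality and (S13) complete the proof. $\square$

### S5. Proof of Theorem 3

**Restatement of Theorem 3.** Every estimator has failure probability at least $(8n')^{-1/2}(1+\Delta^2)^{-n'/2}$ under some law with covariance of rank one and norm $\sigma^2$.

**Proof.** Fix a unit vector $u$, and put $R=(1+\Delta^2)^{1/2}$. Let $P_\pm$ assign mass $(1\pm\Delta/R)/2$ to $\sigma Ru$ and the remaining mass to $-\sigma Ru$. The means are $\pm\Delta\sigma u$, and both covariance matrices equal $\sigma^2uu^\top$.

Regard $T$ as an estimator based on $n'$ observations, ignoring the last one if necessary. The open balls of radius $\Delta\sigma$ about the two means are disjoint. The sum of the two failure probabilities is therefore at least
$$
\sum_x\min\{P_+^{n'}(x),P_-^{n'}(x)\}.
$$
Every sample with equally many observations at the two atoms has probability $(2R)^{-n'}$ under each law. The sum is thus at least
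$$
\binom{n'}{n'/2}(2R)^{-n'}\ge(2n')^{-1/2}R^{-n'}.
$$
One of the two failure probabilities is at least half of this quantity. $\square$

### S6. Proofs of the corollaries

**Proof of Corollary 1.** For every fixed $\varepsilon\in(0,1)$, uniformly over $\mathcal P_n$,
$$
\log K\le4/\varepsilon+40r_n/\varepsilon^2-n\log(1-\varepsilon).
$$
Letting $n\to\infty$ and then $\varepsilon\to0$ shows that $\log K=o(n)$. Theorems 1 and 2 give the upper bounds on the failure probability. The laws in Theorem 3 belong to $\mathcal P_n$ and give the matching lower bound. $\square$

**Proof of Corollary 2.** Put $t=\log(1/\delta)$. At scale $\sigma_n$, taking $\varepsilon=\varepsilon_n$ in (5) gives, for large $n$,
$$
\log K\le44r_n/\varepsilon_n^2=44\varepsilon_n^2t_n\le\varepsilon_nt .
$$
Apply Theorems 1 and 2 with $1+\Delta^2=\exp\{2(1+\varepsilon_n)t/n\}$. Both failure probabilities are at most $e^{-t}$. Because $t\le Cn$, uniformly in $t$,
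$$
\sigma_n\Delta=\{1+o(1)\}\,\sigma(e^{2t/n}-1)^{1/2}.
$$

For the lower bound, fix $0<\kappa<1$ and let $\Delta=\kappa(e^{2t/n}-1)^{1/2}$. By passing to a subsequence, assume that $t/n$ converges.

If the limit is positive, Theorem 3 gives a failure probability larger than $e^{-t}$ for large $n$.

If the limit is zero, use the two normal laws $N(\pm\Delta\sigma u,\sigma^2uu^\top)$. Under one of them, the failure probability is at least
$$
\Phi(-n^{1/2}\Delta)=\exp[-\kappa^2t\{1+o(1)\}],
$$
where $\Phi$ is the standard normal distribution function. This exceeds $e^{-t}$ for large $n$, because $t\to\infty$. $\square$

**Proof of Corollary 3.** We have $N(\hat\mu-\mu)\le\kappa\|\Sigma_0^{-1/2}(\hat\mu-\mu)\|$, so the upper bound follows from Theorem 1.

For the lower bound, choose $u$ with $u^\top\Sigma_0^{-1}u=1$ and $N(u)=\kappa$. Use the two laws of Section S5 with atoms $\pm Ru$. Their common covariance is $uu^\top\preceq\Sigma_0$, and their means are $2\Delta\kappa$ apart in the seminorm $N$. The argument of Section S5 then applies unchanged. $\square$
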